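\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\D{\mathbb{D}}
\def\l{\lambda}
\def\sa{\mathsf{a}}
\def\sfb{\mathsf{b}}
\def\sv{\mathsf{v}}
\def\sw{\mathsf{w}}
\def\sx{\mathsf{x}}
\def\sz{\mathsf{z}}
\def\se{\mathsf{e}}
\def\be{\mathbf{e}}
\def\bm{\mathbf{m}}
\def\bn{\mathbf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ent}{ent}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}{Remark}

\begin{document}

\title{On the Spectral Type of the Square Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 47B36, 28A80, 37D20}
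\keywords{Cantor sets, convolutions, Fibonacci Hamiltonian, absolutely continuous spectrum}

\begin{abstract}
We prove that the square Fibonacci Hamiltonian has purely absolutely continuous spectrum for all sufficiently small coupling constants and all phases. For arbitrary coupling constants, typical phases, and any lattice dimension, we locate the spectral transition. The spectrum is purely absolutely continuous if the dimensions of the spectral measures of the one-dimensional factors add up to more than one, and purely singular continuous if they add up to less than one.
\end{abstract}

\maketitle

\section{Introduction and Main results}

Sums of Cantor sets, and convolutions of the measures they carry, come up in the theory of homoclinic bifurcations \cite{PT} and in the spectral theory of separable operators. One expects such a sum to be large once the dimensions add up to more than one. Moreira and Yoccoz \cite{MY} confirmed this for generic dynamically defined Cantor sets. Positive Lebesgue measure for almost every parameter was proved by Solomyak \cite{So} and Peres and Solomyak \cite{PS} for homogeneous families, and by Gorodetski and Northrup \cite{GN} for nearly affine ones. For convolutions, exceptional parameters do occur \cite{NPS}. As is pointed out in \cite{GN}, applications tend to produce specific sets, whose genericity cannot be checked.

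The main example is a model of a quasicrystal. The Fibonacci Hamiltonian acts on $\ell^2(\Z)$ by
$$
[H_{\l,\omega}\psi](n)=\psi(n+1)+\psi(n-1)+\l\chi_{[1-\alpha,1)}(n\alpha+\omega \bmod 1)\psi(n),
$$
where $\l>0$ is the coupling constant, $\omega\in\T=\R/\Z$ is the phase, $\phi=\frac{1+\sqrt5}{2}$, and $\alpha=1/\phi$. Let $\mu_{\l,\omega}$ be the sum of the spectral measures of $\delta_0$ and $\delta_{-1}$. Its support $\Sigma_\l$ does not depend on $\omega$, has zero Lebesgue measure \cite{Su89}, and is a dynamically defined Cantor set \cite{DGY}. Given $\bar\l=(\l_1,\dots,\l_D)$ and $\bar\omega=(\omega_1,\dots,\omega_D)$, let $H_{\bar\l,\bar\omega}$ be the operator on $\ell^2(\Z^D)$ obtained by letting $H_{\l_j,\omega_j}$ act on the $j$-th coordinate and summing over $j$. For $D=2$ this is the \emph{square Fibonacci Hamiltonian}. Its spectrum is $\Sigma_{\l_1}+\dots+\Sigma_{\l_D}$, and its spectral type is that of
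\begin{equation}\label{e.conv}
\mu_{\l_1,\omega_1}*\dots*\mu_{\l_D,\omega_D}.
\end{equation}

Even-Dar Mandel and Lifshitz \cite{EL} studied an off-diagonal version of this model numerically, looking for the range of couplings with absolutely continuous spectrum. Damanik and Gorodetski \cite{DG11} proved that the spectrum is an interval at small coupling. Damanik, Gorodetski and Solomyak \cite{DGS} showed that the density of states measure is absolutely continuous for almost every pair of small couplings, and asked whether the exceptional set can be removed. The transitions for the spectrum and for the density of states were located, for almost all couplings, in \cite{DG18}. Leclerc \cite{Le} obtained power Fourier decay of the one-dimensional density of states at small coupling. The density of states is an average of \eqref{e.conv} over the phases, so these results do not decide whether \eqref{e.conv} is absolutely continuous.

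Recently Algom, Rodriguez Hertz and Wang \cite{ARW} proved absolute continuity of the convolution of two given self-conformal measures with dimension sum above one, provided that one of the systems is $C^2$ and not conjugate to a linear one. Their theorem does not apply to \eqref{e.conv}. The expanding map on $\Sigma_\l$ is only known to be $C^{1+\varepsilon}$. Moreover, the weights of $\mu_{\l,\omega}$ are norms of matrix products, whose factors change from scale to scale in a way prescribed by $\omega$.

Here we determine the spectral type without excluding any coupling constants.

\begin{Theorem}\label{t.1}
There is $\l_*>0$ such that for all $\l_1,\l_2\in(0,\l_*)$ and all $\omega_1,\omega_2\in\T$ the square Fibonacci Hamiltonian has purely absolutely continuous spectrum.
\end{Theorem}

\begin{Theorem}\label{t.2}
For every $\l>0$ there are a number $d(\l)>0$ and a set $\T_\l\subset\T$ of full measure such that $\mu_{\l,\omega}$ is exact dimensional of dimension $d(\l)$ for $\omega\in\T_\l$, and the following holds. For any $D\ge2$, any $\l_1,\dots,\l_D>0$, and any $\omega_j\in\T_{\l_j}$, the spectrum of $H_{\bar\l,\bar\omega}$ is
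\begin{align*}
&\text{purely absolutely continuous}&&\text{if}\quad d(\l_1)+\dots+d(\l_D)>1,\\
&\text{purely singular continuous}&&\text{if}\quad d(\l_1)+\dots+d(\l_D)<1.
\end{align*}
\end{Theorem}

\begin{Remark}
Both theorems cover the isotropic model, in which all couplings and all phases are equal. Both cases of Theorem \ref{t.2} occur for every $D$. Indeed, $d(\l)\to1$ as $\l\to0$ by Proposition \ref{p.weak}, while $d(\l)\le\dim_H\Sigma_\l\to0$ as $\l\to\infty$ by \cite{DEGT}.
\end{Remark}

\begin{Remark}
We do not treat the critical case $\sum d(\l_j)=1$, and the proof gives no numerical value for $\l_*$.
\end{Remark}

Averaging over the phases answers the question from \cite{DGS}.

\begin{Corollary}\label{c.1}
The density of states measure of the square Fibonacci Hamiltonian is absolutely continuous for all $\l_1,\l_2\in(0,\l_*)$.
\end{Corollary}

Absolutely continuous spectrum also appears at strong coupling, if the lattice dimension is large.

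\begin{Corollary}\label{c.2}
For every $\l>0$ there is $D(\l)$ such that for $D\ge D(\l)$ and $\bar\l=(\l,\dots,\l)$ the spectrum of $H_{\bar\l,\bar\omega}$ is purely absolutely continuous for all $\bar\omega$.
\end{Corollary}

The idea of the proof is to cut each spectral measure into small pieces and to show that the sizes of the pieces are well distributed even when their shape is fixed. Averaging over the sizes then replaces averaging over a parameter. Section \ref{s.ac} contains the resulting criterion for absolute continuity. It is a variant of the $L^1$ Littlewood--Paley argument of \cite{ARW} and of Jin and Sahlsten \cite{JS}. In Section \ref{s.proofs} we verify the criterion. The distribution of sizes comes from non-linearity of the trace map, in the spirit of Dolgopyat \cite{Do}. The idea of detecting this non-linearity at a point of period two is due to Leclerc \cite{Le}; we compute the relevant invariant independently and for all $\l$. Our estimates of solutions use ideas from \cite{JL,DKL}. The main new step is Proposition \ref{p.scales}, which produces cancellation in the presence of arbitrary phase-dependent matrix weights.

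\section{Absolute continuity of convolutions}\label{s.ac}

For an integer $N\ge2$ put $K=\exp(\log^2N)$. We say that a finite compactly supported measure $\mu$ on $\R$ has \emph{property $(F_s)$} if there is $C$ such that the following holds for all large $N$. There are a finite decomposition $\mu=\mu_0+\sum_{j\ge1}\mu_j$ into positive measures and numbers $w_j>0$ such that
\begin{gather}
\|\mu_0\|\le CN^{-2},\qquad \sum_{j\ge1} w_j\le C,\qquad \operatorname{diam}\operatorname{supp}\mu_j\le CK2^{-N}\quad(j\ge1),\label{e.F1}\\
\sum_{j\ge1}\frac{|\widehat{\mu_j}(\xi)|^2}{w_j}\le CNK^{-s}\qquad\text{for }2^{N-1}\le|\xi|\le2^{N+1}.\label{e.F2}
\end{gather}

\begin{Proposition}\label{p.crit}
If $\mu^i$ has property $(F_{s_i})$ for $i=1,\dots,D$, and $s_1+\dots+s_D>1$, then $\mu=\mu^1*\dots*\mu^D$ is absolutely continuous.
\end{Proposition}

\begin{proof}
Let $\Delta_N$ be the smooth Littlewood--Paley projection to the frequencies $2^{N-1}\le|\xi|\le2^{N+1}$. It suffices to show that $\sum_N\|\Delta_N\mu\|_1<\infty$. The kernel of $\Delta_N$ is a rescaled Schwartz function. Hence, if $\eta$ is supported on an interval of length $O(K2^{-N})$,
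$$
\|\Delta_N\eta\|_1\le C(K2^{-N})^{1/2}\|\Delta_N\eta\|_2+CK^{-1}\|\eta\|.
$$
Apply this to each $\eta=\mu^1_{j_1}*\dots*\mu^D_{j_D}$ with all $j_i\ge1$. Sum, and use Plancherel's theorem and the Cauchy--Schwarz inequality with the weights $w^1_{j_1}\cdots w^D_{j_D}$. This gives
$$
\|\Delta_N\mu\|_1\le CN^{-2}+C(K2^{-N})^{1/2}\Big(\int_{2^{N-1}\le|\xi|\le2^{N+1}}\prod_i\sum_{j\ge1}\frac{|\widehat{\mu^i_j}(\xi)|^2}{w^i_j}\,d\xi\Big)^{1/2}.
$$
The last term is at most $CN^{D/2}K^{(1-\sum s_i)/2}$, which is summable in $N$.
\end{proof}

\section{Proofs}\label{s.proofs}

We fix $\l>0$ and drop it from the notation. Until Section \ref{s.weak}, the constants $c,C$ and those implicit in $\asymp$ and $O(\cdot)$ may depend on $\l$, but not on the phase unless this is clear from the context. Inequalities between symmetric matrices are inequalities of quadratic forms.

\subsection{Tiles and the trace map}\label{s.trace}

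We regard $\omega$ as a two-sided sequence of letters, with $\sa$ where the potential is $\l$ and $\sfb$ where it is $0$. Let $\sigma$ be the substitution $\sa\mapsto\sa\sfb$, $\sfb\mapsto\sa$. Put $s_n=\sigma^n\sfb$, so that $s_{n+1}=\sigma^n\sa=s_ns_{n-1}$. For each $n$, the sequence $\omega$ splits uniquely into \emph{$n$-tiles} $\sigma^n\sa$ and $\sigma^n\sfb$. Their types form a Fibonacci sequence $\omega^{(n)}$, indexed so that tile $0$ contains the site $0$. The \emph{digit} $\se_n$ is $1$ if $\omega^{(n)}_0=\sfb$, and $0$ otherwise. Thus $\se_n$ is the number of $n$-tiles, necessarily of type $\sa$, that precede the $n$-tile of the origin inside its $(n+1)$-tile. The digit words that occur are those without two consecutive ones. The phases with $l$ prescribed consecutive digits have measure $O(\phi^{-l})$.

A \emph{representation} $\varrho$ is a pair $\varrho(\sa),\varrho(\sfb)\in SL_2(\C)$, extended to words by $\varrho(ww')=\varrho(w')\varrho(w)$. Its \emph{character} is the point
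$\frac12\big(\tr\varrho(\sa),\tr\varrho(\sfb),\tr\varrho(\sa)\varrho(\sfb)^{-1}\big)$.
Passing from $\varrho$ to $\varrho\circ\sigma$ acts on characters by the trace map
$$
T(\sx_1,\sx_0,\sx_{-1})=(2\sx_1\sx_0-\sx_{-1},\,\sx_1,\,\sx_0).
$$
We write orbits as $(\sx_{n+1},\sx_n,\sx_{n-1})$. The map $T$ preserves the surface
$$
S_\l=\{\sx_1^2+\sx_0^2+\sx_{-1}^2-2\sx_1\sx_0\sx_{-1}=1+\l^2/4\}
$$
and, up to sign, a holomorphic area form on it. The \emph{state} of a solution of $H\psi=z\psi$ at the site $j$ is $(\psi(j),\psi(j-1))^T$. States are propagated by the representation $\rho_z$ given by the matrices $\left(\begin{smallmatrix}z-V&-1\\1&0\end{smallmatrix}\right)$, $V\in\{\l,0\}$. Its character is $\ell(z)=(\frac{z-\l}2,\frac z2,1)\in S_\l$. We use three known facts.
\begin{itemize}
\item[(T1)] A real $E$ belongs to $\Sigma$ if and only if the forward orbit of $\ell(E)$ is bounded. In that case all $|\sx_n|\le1+\l/2$ \cite{Su87}.
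\item[(T2)] The real points of $S_\l$ with bounded full orbit form a locally maximal, topologically mixing hyperbolic Cantor set $\Lambda$. Bounded forward orbits lie on its stable lamination \cite{Cas,DG09,Can}.
\item[(T3)] The line $\ell(\R)$ is transversal to that lamination \cite[Theorem 1.5]{DGY}.
\end{itemize}

Let $t_0=\frac12(3+\sqrt{25+4\l^2})$, and let $X_0,Y_0$ be the roots of $X^2-t_0X+t_0$. The point $\mathbf p=\frac12(Y_0,X_0,Y_0)\in\Lambda$ has period two. The multipliers $\kappa^{\pm1}$ of $T^2$ at $\mathbf p$ satisfy $\kappa+\kappa^{-1}=2t_0-1>7$. By Moser's theorem \cite{Mo} there are real-analytic coordinates at $\mathbf p$ in which
\begin{equation}\label{e.moser}
T^2(x,y)=\big(xU(xy),\,y/U(xy)\big),\qquad U(s)=\kappa(1+bs+\dots),\quad\kappa>1.
\end{equation}

Choose a Markov partition of $\Lambda$ into small disjoint rectangles. These are the vertices of a mixing graph, and a \emph{path} $v$ in this graph has $|v|$ edges. Around each rectangle take a real-analytic chart $(x,y)$, small but much larger than the rectangle, with axes close to the unstable and stable directions. Extend it holomorphically and rescale it to $\D\times\D$, where $\D$ is the unit disc. At the vertex $i_*$ containing $\mathbf p$ we use the coordinates \eqref{e.moser}.

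A \emph{horizontal disc} is the graph of a holomorphic function $\gamma:\D\to\D$, real on the real line, with $|\gamma'|\le1$. Let $\gamma$ be a horizontal disc at the initial vertex of $v$. By the usual graph transform, its image under $T^{|v|}$ contains a horizontal disc $\gamma_v$ at the terminal vertex. In the coordinate $x$, the inverse map is a univalent real map $h_v:\D\to\D$, which depends on $\gamma$. For $|v|\ge1$ its image lies in a fixed compact subset of $\D$. All these maps extend, with the same bounds, to a disc of radius larger than one, so Cauchy's and Koebe's estimates can be used on $\D$. For a single edge, $h_v$ depends on $\gamma$ in a Lipschitz way. By bounded distortion there are numbers $\delta_v$, independent of $\gamma$, with
$$
|h_v'|\asymp\delta_v,\qquad \delta_{vv'}\asymp\delta_v\delta_{v'},\qquad ce^{-C|v|}\le\delta_v\le Ce^{-c|v|}.
$$

If $\gamma^t=(1-t)\gamma+t\tilde\gamma$, then $\partial_t\gamma^t_v=\det DT^{|v|}\cdot(h^t_v)'\cdot(\tilde\gamma-\gamma)\circ h^t_v$. The determinant has modulus $\asymp1$ because area is preserved. Therefore
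\begin{equation}\label{e.area}
\|\gamma_v-\tilde\gamma_v\|\le C\delta_v\|\gamma-\tilde\gamma\|,\qquad \inf_{(-1,1)}|\gamma_v-\tilde\gamma_v|\ge c\,\delta_v\inf_{(-1,1)}|\gamma-\tilde\gamma|.
\end{equation}
In a given rectangle, different futures have disjoint local stable manifolds and different pasts have disjoint local unstable manifolds. So we can fix two loops $a_0,a_1$ at $i_*$, of equal length, such that for all horizontal discs $\gamma,\tilde\gamma$ and all $x,x'\in(-1,1)$
\begin{equation}\label{e.loops}
|\gamma_{a_0}(x)-\tilde\gamma_{a_1}(x)|\ge c,\qquad |h_{a_0}(x)-h_{a_1}(x')|\ge c,
\end{equation}
where both maps $h$ are built from $\gamma$.

By (T1)--(T3) and the inclination lemma, for large $n_0$ the set $T^{n_0}\ell(\Sigma)$ is covered by finitely many horizontal discs $\gamma_r$ of the form $T^{n_0}\ell(g_r(x))=(x,\gamma_r(x))$. We call the indices $r$ \emph{roots}. A \emph{rooted path} $u=rv$ has \emph{level} $n(u)=n_0+|v|$, and we put
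$$
\gamma_u=(\gamma_r)_v,\qquad g_u=g_r\circ h_v,\qquad \delta_u=\delta_v,\qquad\tau(u)=\log|g_u'(0)|.
$$
The map $g_u$ is univalent and real, and $T^{n(u)}\ell(g_u(x))=(x,\gamma_u(x))$. Infinite rooted paths correspond bijectively to the points of $\Sigma$. The cylinders $\Sigma_u\subset g_u((-1,1))$ satisfy
\begin{equation}\label{e.sep}
\operatorname{diam}\Sigma_u\le C\delta_u,\qquad\operatorname{dist}(\Sigma_u,\Sigma\setminus\Sigma_u)\ge c\,\delta_u .
\end{equation}

\subsection{Non-linearity}

\begin{Lemma}\label{l.birk}
For every $\l>0$, the coefficient $b$ in \eqref{e.moser} is not zero.
\end{Lemma}

\begin{proof}
Along an orbit on $S_\l$ the traces $J_n=2\sx_n$ satisfy
\begin{gather}
J_nJ_{n+1}=J_{n-1}+J_{n+2},\label{e.r1}\\
J_{n+2}-J_{n-2}=(J_n+1)(J_{n+1}-J_{n-1}),\label{e.r2}\\
J_n^2+J_{n+1}^2-J_{n-1}J_{n+2}=4+\l^2.\label{e.r3}
\end{gather}
Consider the orbit of the point $(x,y)$. Put $s=xy$, $\varkappa=U(s)^{1/2}$, $g=\varkappa+\varkappa^{-1}$, and $\Gamma=g^2=U+U^{-1}+2$. There are analytic functions $X,Y$ such that $J_n=X(\varkappa^nx,\varkappa^{-n}y)$ for even $n$ and $J_n=Y(\varkappa^nx,\varkappa^{-n}y)$ for odd $n$. Write
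$$
X=X_0+X_1x+X_{-1}y+X_2x^2+\dots,
$$
where the coefficients are now functions of $s$, and do the same for $Y$. Put $A=X_0+1$, $B=Y_0+1$, and $t=X_0+Y_0$.

At $s=0$, identity \eqref{e.r2} gives $gX_{\pm1}=AY_{\pm1}$ and $gY_{\pm1}=BX_{\pm1}$. These numbers are nonzero, since $(x,y)$ are coordinates. After rescaling $y$ we may assume that $X_{-1}=X_1$ and $Y_{-1}=Y_1$ at $s=0$. At $s=0$ we also have
$$
AB=\Gamma=2t+1,\qquad A+B=\tfrac12(\Gamma+3),\qquad \varepsilon:=X_1Y_1/g\ne0.
$$
The $x^2$-terms of \eqref{e.r2} give $(\Gamma-2)X_2-AY_2=\varepsilon=(\Gamma-2)Y_2-BX_2$ at $s=0$. Hence
$$
X_2=\frac{\varepsilon(\Gamma-2+A)}{(\Gamma-1)(\Gamma-4)},\qquad Y_2=\frac{\varepsilon(\Gamma-2+B)}{(\Gamma-1)(\Gamma-4)}.
$$

From now on we work modulo $s^2$. The $x$-terms of \eqref{e.r2} give
$$
g(1-sY_2)X_1=(A-sX_2)Y_1,\qquad g(1-sX_2)Y_1=(B-sY_2)X_1.
$$
Multiplying these, we get
$$
\Gamma=AB+s\big[(\Gamma-B)X_2+(\Gamma-A)Y_2\big]=AB+s\varepsilon\,\frac{2\Gamma-3}{\Gamma-4}.
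$$
The terms of \eqref{e.r1} that depend only on $s$ give $X_0Y_0=t-s\varepsilon\Gamma$, so that $AB=2t+1-s\varepsilon\Gamma$. The corresponding terms of \eqref{e.r3} give
$$
t^2-3X_0Y_0+s\varepsilon\big[2(A+B)-\Gamma(\Gamma-3)\big]=4+\l^2,
$$
that is, $t^2-3t+s\varepsilon(3+7\Gamma-\Gamma^2)=4+\l^2$. Since $2t-3=\Gamma-4$ at $s=0$, we obtain there
$$
\frac{d\Gamma}{ds}=\varepsilon\,\frac{2(\Gamma^2-7\Gamma-3)-\Gamma(\Gamma-4)+2\Gamma-3}{\Gamma-4}=\varepsilon\,\frac{(\Gamma-4)^2-25}{\Gamma-4}=\frac{4\l^2\varepsilon}{\sqrt{25+4\l^2}}.
$$
This is not zero, so $U'(0)\ne0$.
\end{proof}

\begin{Lemma}\label{l.osc}
Let $u,\tilde u$ be rooted paths ending at $i_*$. For a path $v$ starting at $i_*$ put $f(v)=\tau(ua_0v)-\tau(\tilde ua_1v)$. Every such $v$ has two continuations $v_0,v_1$ of length at most $C$ such that, for all further continuations $w_0,w_1$,
$$
c\,\delta_v\le|f(vv_0w_0)-f(vv_1w_1)|\le C(1+|v|)\delta_v .
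$$
\end{Lemma}

\begin{proof}
Let $f_v$ be the holomorphic function on $\D$ that equals $\log|g'_{ua_0v}/g'_{\tilde ua_1v}|$ on the real line, so that $f(v)=f_v(0)$. We build the maps $h$ from the disc $\gamma_{ua_0}$ and its images. By \eqref{e.area}, the discs $\gamma_{ua_0v}$ and $\gamma_{\tilde ua_1v}$ are $O(\delta_v)$-close. The functions $g''/g'$ are uniformly bounded. So for a single edge $v'$ we have
\begin{equation}\label{e.frec}
f_{vv'}=f_v\circ h_{v'}+O(\delta_v),
\end{equation}
with a holomorphic error. Summing a geometric series, we see that \eqref{e.frec} holds for every path $v'$.

Put $k_v=f_v'/h_v'$. By Cauchy's estimate, $k_{vv'}=k_v\circ h_{v'}+O(1)$ for a single edge $v'$, again with a holomorphic error. Iterating and differentiating, we get
\begin{equation}\label{e.k}
|k_v|\le C(1+|v|),\qquad|k_v'|\le C.
\end{equation}

Suppose that $v$ ends at $i_*$, and let $\pi$ be the loop of length two followed by $\mathbf p$. By \eqref{e.moser}, for any horizontal disc $\gamma$ at $i_*$,
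$$
\gamma_\pi(0)=\gamma(0)/\kappa,\qquad h_\pi(x)=\kappa^{-1}\big(x-b\gamma_\pi(0)x^2+\dots\big).
$$
It follows by induction on $l$ that
$$
k_{v\pi^l}(0)=k_v(0)-2bl\,\frac{\gamma_{ua_0v}(0)-\gamma_{\tilde ua_1v}(0)}{h_v'(0)} .
$$
The fraction has modulus at least $c$ by \eqref{e.area} and \eqref{e.loops}, and $b\ne0$. In view of \eqref{e.k}, for any constant $M$ every path $v$ therefore has an extension $v^*$, ending at $i_*$, such that $|v^*|-|v|\le C(M)$ and $|k_{v^*}|\ge M$ on $(-1,1)$. By \eqref{e.frec},
$$
f(v^*a_0w_0)-f(v^*a_1w_1)=f_{v^*}(x_0)-f_{v^*}(x_1)+O(\delta_{v^*}),
$$
where $x_0,x_1$ are real and $|x_0-x_1|\ge c$ by \eqref{e.loops}. The implicit constant does not depend on $M$. The mean value theorem gives the lower bound once $M$ is large, and \eqref{e.k} gives the upper bound.
\end{proof}

\subsection{Renormalization of spectral measures}

For characters in $S_\l$ the commutator has trace $2+\l^2>2$. So the corresponding representations are irreducible and are determined by their characters up to conjugacy, and real characters come from $SL_2(\R)$; see \cite{Go}. Over each chart choose a holomorphic family $\varrho$ of representations with the given characters, real at real points. Along each edge we then have
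$$
\varrho(\sz)\circ\sigma=\Pi(\sz)\varrho(T\sz)\Pi(\sz)^{-1},
$$
where the matrix $\Pi$ is holomorphic, real at real points, and of determinant $\pm1$. Choose similar conjugating matrices for the roots, and multiply them by the matrices $\Pi$ along orbits. This defines matrices $P_u(x)$ such that
$$
\rho_{g_u(x)}\circ\sigma^{n(u)}=P_u(x)\varrho_u(x)P_u(x)^{-1},\qquad\varrho_u(x):=\varrho(x,\gamma_u(x)).
$$

\begin{Lemma}\label{l.tile}
If $n_0$ is large enough, the following holds for $E=g_u(x)\in\Sigma_u$.
\begin{itemize}
\item[(a)] There is $j\in[2,C]$ such that $|\tr\varrho_u(x)(s_j)|\le2-c$.
\item[(b)] If a solution of $H\psi=E\psi$ has state $P_u(x)\sv$ at the left end of an $n(u)$-tile $I$, then $\|\psi\|_{\ell^2(I)}^2\asymp|\sv|^2/\delta_u$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) By (T1) and compactness, it suffices to show that no bounded forward orbit has $|\sx_j|\ge1$ for all $j\ge2$. Otherwise a limit of its shifts is a full orbit with $1\le|\sx_j|\le|\sx_0|$ for all $j$. From $2\sx_1\sx_0=\sx_2+\sx_{-1}$ we get $|\sx_1|=1$ and $|\sx_{-1}|=|\sx_0|$. From $2\sx_0\sx_{-1}=\sx_1+\sx_{-2}$ we get $|\sx_{-1}|=1$. So all $|\sx_j|=1$ and $\sx_{-1}=\sx_1\sx_0$, which forces $\l=0$.

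(b) Write $n=n(u)$, $P=P_u(x)$, and $\varrho=\varrho_u(x)$. For a word $w$, let $\mathcal H_w\ge0$ be the matrix of the form $\sv\mapsto\|\psi\|^2$, where $\psi$ is the solution along $\sigma^nw$ with initial state $P\sv$. Then $\mathcal H_{ww'}=\mathcal H_w+\varrho(w)^T\mathcal H_{w'}\varrho(w)$. Differentiating the product of transfer matrices gives
$$
\frac{d}{dE}\tr\rho_E(\sigma^nw)=\pm\tr\big(\varrho(w)\mathsf J\mathcal H_w\big),\qquad\mathsf J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
Let $\mathcal N=\tr(\mathcal H_\sa+\mathcal H_\sfb)$. Taking $w=\sa,\sfb,\sa\sfb$, we get $\delta_u^{-1}\asymp|\frac d{dE}T^n\ell(E)|\le C\mathcal N$.

Now take $w=s_j$ from (a). The matrix $\varrho(w)$ lies in a compact set of elliptic matrices, so the form $\sv\mapsto\sv^T\varrho(w)\mathsf J\sv$ is uniformly definite. Since $w$ contains both letters,
$$
\mathcal N\asymp\tr\mathcal H_w\asymp\Big|\frac d{dE}\tr\rho_E(\sigma^nw)\Big|\le C\delta_u^{-1}.
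$$
Thus $\mathcal N\asymp\delta_u^{-1}$. An elliptic matrix moves every real direction, so $\mathcal H_{ww}\ge c\mathcal NI$. The square $s_js_j=\sigma^{j-1}(\sa\sa)$ occurs in every Fibonacci factor of some fixed length. This proves (b) for tiles of level $n+C$, and it remains to increase $n_0$ by $C$.
\end{proof}

Fix a phase $\omega$. Let $R_u(x)=\rho_{g_u(x)}(t)P_u(x)$, where $t$ is the part of the $n(u)$-tile of the origin that lies to the left of the origin. Then
$$
R_{uv}(x)=R_u(h_v(x))\,Q_{u,v}(x),
$$
where $Q_{u,v}$ is the product along the orbit of the matrices $\varrho(\sa)^{\se_l}\Pi$, $n(u)\le l<n(uv)$. Put
$$
A_u=|g_u'(0)|^{1/2}R_u(0),\qquad Y_{u,v}=A_u^{-1}A_{uv}.
$$
For a digit word $\be$ of length $|v|$, let $W(v,\be)$ be the supremum of $\|Y_{u,v}\|^2$ over all $u$ and all phases whose digits at these levels form $\be$. Clearly $W(vv',\be\be')\le W(v,\be)W(v',\be')$. When $u$ and $\omega$ are given, $\be$ always denotes the digits that follow the level $n(u)$.

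\begin{Lemma}\label{l.dist}
\begin{itemize}
\item[(a)] The matrices $R_u(0)^{-1}R_u(x)$ are uniformly bounded on $\D$.
\item[(b)] $\|Y_{u,v}\|^2\asymp\delta_v\|Q_{u,v}(x)\|^2\asymp W(v,\be)\le Ce^{-c|v|}$.
\item[(c)] Suppose that $u,\tilde u$ have the same level and the same last $m$ edges. Then the functions $\gamma_u$, $g_u'/g_u'(0)$ and $R_u(0)^{-1}R_u$ change by $O(e^{-cm})$ when $u$ is replaced by $\tilde u$. For every continuation $v$,
\begin{gather*}
Y_{\tilde u,v}=(I+O(e^{-cm}))\,Y_{u,v},\\
\tau(\tilde uv)-\tau(\tilde u)=\tau(uv)-\tau(u)+O(e^{-cm}).
\end{gather*}
\end{itemize}
\end{Lemma}

\begin{proof}
First let $E=g_{uv}(x)\in\Sigma_{uv}$, and let $I_l$ be the $l$-tile of the origin. By Lemma \ref{l.tile}(b),
\begin{equation}\label{e.ratio}
\delta_v\|Q_{u,v}(x)\|^2\asymp\sup_{H\psi=E\psi}\ \|\psi\|^2_{\ell^2(I_{n(u)})}\big/\|\psi\|^2_{\ell^2(I_{n(uv)})}.
\end{equation}
By the same lemma, a solution has comparable norms on adjacent $l$-tiles. The tile $I_{l+2}$ contains $I_l$ and one of its neighbors. So the norm grows by a factor $1+c$ every two levels, and
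\begin{equation}\label{e.bunch}
\delta_v\|Q_{u,v}(x)\|^2\le Ce^{-c|v|}.
\end{equation}

We now compare products along nearby orbits. Write $Q_{[i,j]}=Q_i\cdots Q_j$. For any matrices $\varepsilon_j$,
\begin{align*}
\prod_{j=1}^n(I+\varepsilon_j)Q_j&=Q_{[1,n]}\prod_{j=1}^n\big(I+Q_{[j,n]}^{-1}\varepsilon_jQ_{[j,n]}\big)\\
&=\prod_{j=1}^n\big(I+Q_{[1,j-1]}\varepsilon_jQ_{[1,j-1]}^{-1}\big)\cdot Q_{[1,n]},
\end{align*}
and $\|Q^{-1}\|=\|Q\|$ for our matrices.

If we change $x$ and keep the disc, then $\varepsilon_j=O(\delta_{v''})$, where $v''$ is the part of the path after step $j$. By \eqref{e.bunch}, the factor at distance $l$ from the end of the first product is $I+O(e^{-cl})$. This proves (a), and extends \eqref{e.bunch} to all $x\in\D$.

If we replace $\gamma_u$ by $\gamma_{\tilde u}$ and keep $x$ and the digits, then \eqref{e.area} gives $\varepsilon_j=O(\delta_{v'}\|\gamma_u-\gamma_{\tilde u}\|)$, where $v'$ is the part of the path before step $j$. The second product shows that
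\begin{equation}\label{e.hol}
Q_{\tilde u,v}(x)=\big(I+O(\|\gamma_u-\gamma_{\tilde u}\|)\big)Q_{u,v}(x).
\end{equation}
Together with (a), this proves (b).

In (c), the claim about $\gamma_u$ is \eqref{e.area}. Each of $g_u'/g_u'(0)$ and $R_u(0)^{-1}R_u$ is a product whose factor at distance $l$ from the end is $I+O(e^{-cl})$. For $l\le m/2$ this factor changes by $O(e^{Cl-cm})$ when $u$ is replaced by $\tilde u$. Splitting the product at a small multiple of $m$ gives the claim. The last two assertions follow from these, from \eqref{e.hol}, and from the fact that $h_v(0)$ and $\log|h_v'(0)|$ change by $O(\|\gamma_u-\gamma_{\tilde u}\|)$.
\end{proof}

Let $\bm$ be the $2\times2$ matrix spectral measure of the pair $(\delta_0,\delta_{-1})$, so that $\mu:=\mu_{\l,\omega}=\tr\bm$. Define a positive matrix measure $\bn_u$ on $(-1,1)$ by
$$
\bm=(g_u)_*\big(|g_u'|\,R_u\bn_uR_u^T\big)\quad\text{on }g_u((-1,1)).
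$$

\begin{Lemma}\label{l.meas}
\begin{itemize}
\item[(a)] $\bm(\Sigma_u)\asymp A_uA_u^T$.
\item[(b)] If $u,\tilde u$ have the same level and the same terminal vertex, then for one choice of the sign, and all $f$ supported in a fixed compact subset of $(-1,1)$,
$$
\Big\|\int f\,d\bn_u\pm\int f\,d\bn_{\tilde u}\Big\|\le C\|\gamma_u-\gamma_{\tilde u}\|\,\|f\|_{C^4}.
$$
\end{itemize}
\end{Lemma}

\begin{proof}
Fix $E=g_u(x_0)\in\Sigma_u$. Let $x\in\D$, $\eta=|\im x|>0$, and $z=g_u(x)$. Then $|\im z|\asymp\eta\delta_u$ and $|z-E|\le C\delta_u$. Let $\psi^\pm$ be the solutions of $H\psi=z\psi$ that are square summable at $\pm\infty$. Write their states at the left end of the $k$-th $n(u)$-tile as $P_u(x)\sv_k^\pm$. Then
\begin{equation}\label{e.coc}
\sv^\pm_{k+1}=\varrho_u(x)\big(\omega_k^{(n(u))}\big)\sv^\pm_k,
\end{equation}
and the states at the origin are $R_u(x)\sv_0^\pm$. Put
$$
\mathsf M(\sv,\sv')=\frac{\sv\sv'^T+\sv'\sv^T}{2\det(\sv,\sv')},\qquad\mathsf M_u(x)=\mathsf M(\sv_0^+,\sv_0^-).
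$$
The usual formula for the Green function reads
\begin{equation}\label{e.green}
\int\frac{\bm(dt)}{t-z}=\pm R_u(x)\mathsf M_u(x)R_u(x)^T+\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}

On the $k$-th tile, compare $\psi^\pm$ with the solution $\psi_E$ at energy $E$ that has the same initial state. By variation of constants, $\psi_E=\psi^\pm+(E-z)\mathcal V\psi^\pm$. The kernel of the Volterra operator $\mathcal V$ is built from the two solutions at energy $E$ with initial states given by the columns of $P_u(x_0)$. By Lemma \ref{l.tile}(b), its Hilbert--Schmidt norm is $O(\delta_u^{-1})$. Hence $\|\psi_E\|\le C\|\psi^\pm\|$ on the tile. Lemma \ref{l.dist}(a) applies to $P_u$, which is $R_u$ for a phase whose lower digits vanish. So the squared norm of $\psi^\pm$ on the tile is at least $c|\sv_k^\pm|^2/\delta_u$.

Let $\sw^\pm=R_u(x_0)^{-1}R_u(x)\sv_0^\pm$, so that $|\sw^\pm|\asymp|\sv_0^\pm|$. Let $\mathsf h(\sw)=\im(\sw_1\overline{\sw_2})$. This form is preserved up to sign by real matrices of determinant $\pm1$. By Green's identity, $\mathsf h(\sw^+)$ and $\mathsf h(\sw^-)$ have opposite signs, and their moduli are $|\im z|$ times the squared norms of $\psi^\pm$ on the respective half-lines. Since $|\sv_{k+1}^\pm|\asymp|\sv_k^\pm|$, we get
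\begin{equation}\label{e.cone}
c\,\eta\sum_{\pm k\ge0}|\sv_k^\pm|^2\le|\mathsf h(\sw^\pm)|\le C|\sv_0^\pm|^2 .
\end{equation}
In particular, the angle between $\sv_0^+$ and $\sv_0^-$ is at least $c\eta$.

(a) Take $x=x_0+i\eta$ with a fixed small $\eta$. By \eqref{e.cone}, the slopes of $\sw^\pm$ lie in compact subsets of opposite open half-planes. So the imaginary part of $\mathsf M(\sw^+,\sw^-)$ is bounded and uniformly definite. Now \eqref{e.green} gives
\begin{equation}\label{e.poisson}
\int\frac{\delta_u\,\bm(dt)}{(t-E)^2+\delta_u^2}\asymp R_u(0)R_u(0)^T\qquad(E\in\Sigma_u).
\end{equation}
This implies the upper bound. For the lower bound, apply \eqref{e.poisson} to $uv$ with $E\in\Sigma_{uv}$. Estimate the integral over $\Sigma\setminus\Sigma_u$ by \eqref{e.sep} and by \eqref{e.poisson} for $u$. The result is
$$
c\,R_{uv}(0)R_{uv}(0)^T\le\delta_{uv}^{-1}\bm(\Sigma_u)+C\delta_vR_u(0)R_u(0)^T.
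$$
By Lemma \ref{l.dist}, the left side is at least $ce^{c|v|}\delta_vR_u(0)R_u(0)^T$. It remains to take $|v|$ equal to a large constant.

(b) Let $\varepsilon=\|\gamma_u-\gamma_{\tilde u}\|$. The matrices in \eqref{e.coc} for $u$ and for $\tilde u$ differ by $O(\varepsilon)$. Hence $\det(\sv_k^\pm,\tilde\sv_k^\pm)$ changes by $O(\varepsilon|\sv_k^\pm||\tilde\sv_k^\pm|)$ at each step, and it tends to zero as $k\to\pm\infty$. By \eqref{e.cone}, the angle between $\sv_0^\pm$ and $\tilde\sv_0^\pm$ is $O(\varepsilon/\eta)$. Therefore
$$
\|\mathsf M_u(x)-\mathsf M_{\tilde u}(x)\|\le C\varepsilon\eta^{-3}.
$$
By \eqref{e.green}, $\mathsf M_u(x)$ differs from $\pm\int(t-x)^{-1}\bn_u(dt)$ by a function holomorphic in $\D$. Take an extension $\tilde f$ of $f$, compactly supported in $\D$, with $|\bar\partial\tilde f|\le C\|f\|_{C^4}\eta^3$. The Cauchy--Green formula gives $\int f\,d\bn_u=\pm\frac1\pi\int_\D\bar\partial\tilde f\cdot\mathsf M_u$, and (b) follows.
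\end{proof}

By Lemma \ref{l.meas}(a) and additivity of $\bm$, for every $l$ and every digit word $\be$ of length $l$,
\begin{equation}\label{e.sum}
\sum_{|v|=l}Y_{u,v}Y_{u,v}^T\asymp I,\qquad\sum_{|v|=l}W(v,\be)\asymp1.
\end{equation}
The same lemma gives
\begin{equation}\label{e.sub}
\mu(\Sigma_u)\asymp\|A_u\|^2,\qquad\mu(\Sigma_{uv})\le C\mu(\Sigma_u)W(v,\be).
\end{equation}

\subsection{Distribution of the sizes of cylinders}

\begin{Proposition}\label{p.scales}
For all large $n$, every phase, every path $w$, and every interval $J$ with $|J|\ge\exp(-\log^3n)$,
$$
\sum_{n(u)=n,\ \tau(uw)\in J}\mu(\Sigma_u)\le C|J|,
$$
where the sum is over rooted paths $u$ that can be continued by $w$.
\end{Proposition}

\begin{proof}
Let $\theta_0\le|\theta|\le\exp(\log^3n)$, where $\theta_0$ is a large constant. For $n(u)\le n$ put
$$
\mathcal S_u=\sum_vA_{uv}A_{uv}^T,\qquad\mathcal X_u=\sum_ve^{i\theta\tau(uvw)}A_{uv}A_{uv}^T,
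$$
where $v$ runs over the paths with $n(uv)=n$ that end at the initial vertex of $w$. Both sums are additive under subdivision of cylinders. By \eqref{e.sum} and mixing,
\begin{equation}\label{e.S}
\mathcal S_u\asymp A_uA_u^T\qquad\text{if }n(u)\le n-C.
\end{equation}
For such $u$ let $\beta(u)=\|\mathcal S_u^{-1/2}\mathcal X_u\mathcal S_u^{-1/2}\|\le1$, and let $\beta_l$ be the maximum of $\beta(u)$ over the level $l$. It is non-decreasing in $l$. We will show that
\begin{equation}\label{e.beta}
\beta_{n_0}\le\exp(-n^{1/3}).
\end{equation}
This suffices. Indeed, let $\nu$ be the measure that gives mass $\tr A_uA_u^T\asymp\mu(\Sigma_u)$ to the point $\tau(uw)$, for each $u$ of level $n$. Then \eqref{e.beta} bounds $|\widehat\nu(\theta)|$ by $C\exp(-n^{1/3})$, and Esseen's inequality $\nu(J)\le C|J|\int_{|\theta|\le1/|J|}|\widehat\nu|$ gives the proposition.

Put $L=\lfloor\sqrt n\rfloor$ and $\eta=\log^{-3}|\theta|$. Suppose that $l+L\le n-C$ and $\beta:=\beta_{l+L}\ge\exp(-n^{1/3})$. We claim that
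\begin{equation}\label{e.gain}
\beta(u)\le(1-\eta^C)\beta\qquad\text{for every $u$ of level $l$}.
\end{equation}
Since $\eta\ge\log^{-9}n$, applying this $\lfloor\sqrt n/2\rfloor$ times yields \eqref{e.beta}.

\emph{Step 1: the case of near equality.} Choose $\psi,\psi'\in\C^2$ with $\psi^*\mathcal S_u\psi=\psi'^*\mathcal S_u\psi'=1$ and $\psi'^*\mathcal X_u\psi=\beta(u)$. For a continuation $y$ of $u$ put
$$
p_y=\tfrac12\big(\psi^*\mathcal S_{uy}\psi+\psi'^*\mathcal S_{uy}\psi'\big),\qquad\xi_y=\beta^{-1}\psi'^*\mathcal X_{uy}\psi .
$$
For $|y|=L$ we have $|\xi_y|\le p_y$, and hence $|\xi_y-p_y|^2\le2p_y(p_y-\re\xi_y)$. Over these $y$ we have $\sum p_y=1$ and $\sum\xi_y=\beta(u)/\beta$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e.near}
\sum_{|y|=L}|\xi_y-p_y|\le\varepsilon:=\sqrt{2(1-\beta(u)/\beta)}.
\end{equation}
We must show that $\varepsilon\ge\eta^C$.

\emph{Step 2: two pasts that the matrices do not distinguish.} Let $m=\lceil C_1\log(1/\eta)\rceil$, with $C_1$ a large constant. Fix a path $a_*$ of bounded length from the end of $u$ to $i_*$. Consider the $2^m$ paths
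$$
a=a_*a_{i_1}\cdots a_{i_m}a_0^m,\qquad i_1,\dots,i_m\in\{0,1\}.
$$
The vectors $\psi_a=A_{ua}^T\psi$ and $\psi'_a=A_{ua}^T\psi'$ have norms at least $\eta^C$, because $|a|=O(m)$. By the pigeonhole principle on $S^3\times S^3$, there are two such paths $a\ne\tilde a$ for which the unit vectors along $\psi_a$ and $\psi_{\tilde a}$ are $\eta$-close, and so are the unit vectors along $\psi'_a$ and $\psi'_{\tilde a}$. Put $q=|\psi_a||\psi'_a|$ and $\tilde q=|\psi_{\tilde a}||\psi'_{\tilde a}|$.

For $|av|=L$ let $f(v)=\tau(uav)-\tau(u\tilde av)$ and
$$
\widehat{\mathcal X}_{av}=A_{uav}^{-1}\mathcal X_{uav}(A_{uav}^T)^{-1}=\sum_{v'}e^{i\theta\tau(uavv'w)}Y_{uav,v'}Y_{uav,v'}^T,
$$
and define $\widehat{\mathcal X}_{\tilde av}$ in the same way. Then
$$
\beta\xi_{av}=\psi_a'^*\,Y_{ua,v}\widehat{\mathcal X}_{av}Y_{ua,v}^T\,\psi_a,\qquad\|\widehat{\mathcal X}_{av}\|\le C\beta .
$$
By Lemma \ref{l.dist}(c) and \eqref{e.sum},
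$$
Y_{u\tilde a,v}=(I+O(\eta))Y_{ua,v},\qquad\widehat{\mathcal X}_{\tilde av}=e^{-i\theta f(v)}\widehat{\mathcal X}_{av}+O(|\theta|e^{-cL}).
$$
The last error is at most $\eta\beta$. Consequently
$$
\big|\xi_{\tilde av}/\tilde q-e^{-i\theta f(v)}\xi_{av}/q\big|\le C\eta\|Y_{ua,v}\|^2 .
$$
Sum over $v$ using \eqref{e.sum}, replace $\xi$ by $p$ using \eqref{e.near}, and take imaginary parts. We obtain
\begin{equation}\label{e.sin}
\frac1q\sum_vp_{av}|\sin\theta f(v)|\le C\eta+\varepsilon\eta^{-C}.
\end{equation}

\emph{Step 3: the sizes do distinguish them.} After their last difference, $a$ and $\tilde a$ have a common suffix $t$ with $\delta_t\ge\eta^C$. It is preceded by $a_0$ in one of them and by $a_1$ in the other. So Lemma \ref{l.osc} applies to $f$, up to sign.

Stop each path $v$ at its first prefix $v'$ with $\delta_{tv'}\le(|\theta|\log^2|\theta|)^{-1}$. Then $|tv'|\le C\log|\theta|$, which is much smaller than $L$. The lemma gives two bounded extensions of $v'$ such that any value of $\theta f$ on the first and any value of $\theta f$ on the second differ by an amount between $c\log^{-2}|\theta|$ and $1$. Hence $|\sin\theta f|\ge c\log^{-2}|\theta|$ throughout one of the two extensions. By \eqref{e.S}, that extension carries $p$-mass at least $cp_{av'}$. Also $\sum_{v'}p_{av'}=p_a\ge cq$ by \eqref{e.S}.

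Thus the left side of \eqref{e.sin} is at least $c\log^{-2}|\theta|$. For large $\theta_0$ this exceeds $2C\eta$, so $\varepsilon\ge\eta^C$. This proves \eqref{e.gain}.
\end{proof}

\subsection{Verification of the criterion}

For $s,q\in(0,1]$ and a digit word $\be$ of length $l$ put
$$
Z(\be)=\sum_{|v|=l}W(v,\be)\big(W(v,\be)/\delta_v^s\big)^q .
$$
We call a phase \emph{$s$-regular} if there are $q,c>0$ such that $Z(\se_n\cdots\se_{n+l-1})\le e^{-cl}$ for all large $n$ and all $l\ge(\log n)^{3/2}$.

\begin{Proposition}\label{p.F}
If $\omega$ is $s$-regular, then $\mu_{\l,\omega}$ has property $(F_s)$.
\end{Proposition}

\begin{proof}
Let $\mathcal U$ be the set of rooted paths stopped at the first moment when $\delta_u\le K2^{-N}$. Their levels are $\asymp N$. Let $\mathcal V$ be the set of paths stopped at the first moment when $\delta_v\le1/K$. Their lengths are $\asymp\log^2N$. Call a continuation $v\in\mathcal V$ of $u\in\mathcal U$ \emph{good} if $W(v,\be)\le\delta_v^s$. This notion depends on $u$ only through its level and terminal vertex.

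Let $\mu_u$ be the restriction of $\mu$ to the union of the good cylinders $\Sigma_{uv}$. Let $w_u=\mu(\Sigma_u)$, and let $\mu_0=\mu-\sum_u\mu_u$. By \eqref{e.sub} and regularity, $\|\mu_0\|\le CK^{-c}$. So \eqref{e.F1} holds.

Put $G_u=(g_u-g_u(0))/g_u'(0)$ and $\mathcal C_u=R_u(0)^{-1}R_u$. Let
$$
F_u(t)=\int e^{-itG_u}\,G_u'\,\mathcal C_u\,d\bn_u\,\mathcal C_u^T,
$$
where the integral is over the preimage under $g_u$ of the good cylinders. Then
$$
|\widehat{\mu_u}(\xi)|=\big|\tr\big(A_uF_u(\xi g_u'(0))A_u^T\big)\big|\le Cw_u\|F_u(\xi g_u'(0))\|,
$$
and $|\xi g_u'(0)|\asymp K$ for the frequencies in \eqref{e.F2}.

The function $F_u$ is the Fourier transform of a positive matrix measure of bounded mass on a bounded interval. By \eqref{e.sep}, Lemma \ref{l.meas}(a), and goodness, this measure gives mass $O(K^{-s})$ to every interval of length $1/K$. By Plancherel's theorem, the integral of $\|F_u\|^2+\|F_u'\|^2$ over $|t|\le CK$ is $O(K^{1-s})$. Hence
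\begin{equation}\label{e.L2}
\sum_{0\le j\le CK}\ \sup_{j\le|t|\le j+1}\|F_u(t)\|^2\le CK^{1-s}.
\end{equation}

Let $m=\lceil\log^3N\rceil$. Divide $\mathcal U$ into classes according to the level $n$ and the path $w$ formed by the last $m$ edges. Let $u,\tilde u$ be in the same class. In the coordinate $x$, their good cylinders are $O(e^{-cm})$-close to each other, and are at distance at least $c/K$ from the rest of the respective spectra. So a single cutoff function, of $C^4$ norm $O(K^4)$, selects the good cylinders for both. By Lemmas \ref{l.dist}(c) and \ref{l.meas}(b),
$$
\|F_u(t)\|\le\|F_{\tilde u}(t)\|+CK^4e^{-cm}\le\|F_{\tilde u}(t)\|+K^{-1}\qquad(|t|\le CK).
$$

Fix one $\tilde u$ in the class, and write the other members as $u=u'w$. By \eqref{e.sub}, $w_u\le C\mu(\Sigma_{u'})W(w,\be)$, where $\be$ consists of the digits at the levels $n-m,\dots,n-1$. For $j\asymp K$, the condition $j\le|\xi g_u'(0)|\le j+1$ confines $\tau(u'w)$ to an interval of length $\asymp1/K$. By Proposition \ref{p.scales}, the members of the class that satisfy it have total weight at most $CW(w,\be)/K$.

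Combining this with \eqref{e.L2}, we see that the class contributes at most $CW(w,\be)K^{-s}$ to the sum in \eqref{e.F2}. Now sum over $w$ using \eqref{e.sum}, and over the $O(N)$ possible levels.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.2}]
By Lemma \ref{l.dist}(b), $W(v,\be)/\delta_v^s$ is exponentially small in $|v|$ if $s=s(\l)>0$ is small enough. By \eqref{e.sum}, every phase is then $s$-regular. Propositions \ref{p.F} and \ref{p.crit} apply for $D>1/s$.
\end{proof}

\subsection{Typical phases}

We use the following result of Feng \cite[Theorem 5.5]{F}. Let $\Phi$ be a positive function on the words of a subshift, with $\Phi(IJ)\le C\Phi(I)\Phi(J)$. Suppose that any two words $I,J$ can be joined by a word $M$ of bounded length so that $\Phi(IMJ)\ge c\Phi(I)\Phi(J)$. Then there is an ergodic invariant probability measure that gives each cylinder $[I]$ a mass $\asymp\Phi(I)/\sum_{|I'|=|I|}\Phi(I')$.

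\begin{proof}[Proof of Theorem \ref{t.2}]
Consider the subshift of pairs (path, digit sequence), with $\Phi=W$. We check the joining condition. Join two paths $v,v'$ by a path of a fixed large length $L$. Insert between $\be$ and $\be'$ a digit word that begins and ends with $0$. Evaluate the matrix $Q$ of the whole word along the orbit of an energy in $\Sigma$. It has the form $B_1\varrho(t)\Pi'B_2$, where $B_1,B_2$ correspond to the two given words, $\Pi'$ is bounded, and only $t$ depends on the inserted digits. As these digits vary, $t$ runs over all prefixes of $s_L$ that are followed by $\sa$.

If $L$ is large, $s_L$ contains the square of the word $s_j$ from Lemma \ref{l.tile}(a). So some $t$ and $ts_j$ are both available. Since $\varrho(s_j)$ is uniformly elliptic, one of these two choices gives a product of norm at least $c\|B_1\|\|B_2\|$. This is the joining condition.

There are $\asymp\phi^l$ digit words of length $l$. By \eqref{e.sum}, we obtain an ergodic measure $\mathbb Q$ with $\mathbb Q[v,\be]\asymp\phi^{-|v|}W(v,\be)$. By the Shannon--McMillan--Breiman and Kingman theorems, there are constants $h,\chi$ such that, along the prefixes of length $l$ of $\mathbb Q$-almost every sequence,
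$$
-\tfrac1l\log W(v,\be)\to h,\qquad-\tfrac1l\log\delta_v\to\chi .
$$
Both are positive, $h$ by Lemma \ref{l.dist}(b). Put $d(\l)=h/\chi$.

For each root $r$ we have $\mu(\Sigma_{rv})\asymp W(v,\be)$. So under $d\omega\,\mu_{\l,\omega}(dE)$, the joint law of the path of $E$ and of the digits of $\omega$ from level $n_0$ on is absolutely continuous with respect to $\mathbb Q$. By \eqref{e.sep}, $\mu_{\l,\omega}$ is exact dimensional of dimension $d(\l)$ for almost every $\omega$.

Let $0<s<d(\l)$, and let $z_l(q)=\phi^{-l}\sum_{|\be|=l}Z(\be)$. Then $z_{l+l'}\le Cz_lz_{l'}$ and $z_l(q)\asymp\int(W/\delta_v^s)^q\,d\mathbb Q$, uniformly in $q\le1$. For a constant $M$ and $q=M/l$, the integral tends to $e^{-M(h-s\chi)}$ as $l\to\infty$, by bounded convergence. Take $M$ and then $l$ large, and fix the corresponding $q$. Submultiplicativity now shows that $z_l(q)$ decays exponentially in $l$.

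By Markov's inequality, for some $c>0$ the phases with $Z(\se_n\cdots\se_{n+l-1})>e^{-cl}$ have measure $O(e^{-cl})$, uniformly in $n$. By the Borel--Cantelli lemma, almost every phase is $s$-regular.

Let $\T_\l$ be the set of phases that are $s$-regular for all rational $s\in(0,d(\l))$ and for which $\mu_{\l,\omega}$ has exact dimension $d(\l)$. If $\sum d(\l_j)>1$, Propositions \ref{p.F} and \ref{p.crit} show that \eqref{e.conv} is absolutely continuous. If $\sum d(\l_j)<1$, the product measure is carried by a set of Hausdorff dimension less than one, and hence so is \eqref{e.conv}. The convolution has no atoms, because its factors have none.
\end{proof}

\subsection{Small coupling}\label{s.weak}

\begin{Proposition}\label{p.weak}
For every $s\in(0,1)$ there are $q>0$ and $\l_s>0$ such that for $0<\l<\l_s$ the quantity $\max_{|\be|=l}Z(\be)$ decays exponentially in $l$. In particular, every phase is $s$-regular, and $d(\l)\ge s$.
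\end{Proposition}

\begin{proof}
The last assertion follows from the first by the Borel--Cantelli lemma. The constants obtained so far are not uniform as $\l\to0$, so we begin with an estimate that is.

\emph{Step 1: growth of solutions.} By the Cayley--Hamilton theorem, for every element $w$ of the free group there are real polynomials $p_i^w$ in the character such that, for every representation,
$$
\varrho(w)=p^w_0I+p^w_1\varrho(\sa)+p^w_2\varrho(\sa\sfb)+p^w_3\varrho(\sa\sfb\sa).
$$
Let $\Psi_L(\sz)\ge1$ be the maximum of $\sum_i|p_i^w(\sz)|$ over the Fibonacci factors $w$ of length at most $\phi^L$ and their inverses.

Let $\l\le1$, $E\in\Sigma$, $H\psi=E\psi$, and $l\ge2$. By (T1), $\sz_l=T^l\ell(E)\in[-2,2]^3$. The left end of every $l$-tile is followed by the word $s_{l+1}$. For a state $\mathsf u$, let $|\mathsf u|_l$ be the norm of the solution along $s_{l+1}$ with initial state $\mathsf u$. If $\mathsf u_k$ is the state of $\psi$ at the left end of tile $k$, then $|\mathsf u_k|_l$ lies between the norm of $\psi$ on tile $k$ and its norm on the tiles $k,k+1$.

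Call eight consecutive $l$-tiles a \emph{block}. Every block $I'$ contains five tiles $k,\dots,k+4$ whose types begin with $\sa\sfb\sa$. For $|j-k|\le\phi^L$ we have $\mathsf u_j=\sum_{i=0}^3p_i^w(\sz_l)\mathsf u_{k+i}$, with $w$ as in the definition of $\Psi_L$. So if two blocks $I,I'$ lie in a run of at most $\phi^L$ tiles, then
\begin{equation}\label{e.blocks}
\|\psi\|_{\ell^2(I)}^2\le8\Psi_L(\sz_l)^2\|\psi\|_{\ell^2(I')}^2 .
\end{equation}

Let $B_l$ be the block that starts with the $l$-tile of the origin. These blocks increase with $l$. The block $B_{l+3}$ contains $B_l$ and the next block of level $l$. So by \eqref{e.blocks} the norm of $\psi$ on $B_l$ grows by an absolute factor larger than one every three levels. Also, $B_{l+L}$ contains at least $\phi^{L-1}$ disjoint blocks of level $l$, and at most $\phi^{L+6}$ tiles of level $l$. Thus there is an absolute constant $c_0>0$ such that
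$$
\|\psi\|^2_{\ell^2(B_{l+L})}\ge e^{L\zeta_L(\sz_l)}\|\psi\|^2_{\ell^2(B_l)},\qquad\zeta_L:=\frac1L\log\max\big(c_0e^{c_0L},\,c_0\phi^L\Psi_{L+6}^{-2}\big).
$$
The function $\zeta_L$ is continuous on $\R^3$ and independent of $\l$. In \eqref{e.ratio} tiles may be replaced by blocks. So along the orbit of any $E\in\Sigma_{uv}$,
\begin{equation}\label{e.Wup}
\log W(v,\be)\le C(\l,L)-L\sum_{0\le j<|v|/L}\zeta_L(\sz_{n(u)+jL}).
\end{equation}

\emph{Step 2: passing to the limit.} Put $\chi_L=\frac1L\log\|DT^L\|$, where the derivative is taken in $\R^3$. Let $C_0\ge c_0$ bound $\chi_1$ on $[-2,2]^3$, and put $q=c_0/C_0$. For a suitable $C$, the function
$$
\Phi(v)=\log\big(C\max_\be W(v,\be)^{1+q}\delta_v^{-qs}\big)
$$
is subadditive. By the subadditive variational principle \cite{CFH},
$$
\lim_{l\to\infty}\frac1l\log\sum_{|v|=l}e^{\Phi(v)}=\sup_\nu\Big(\ent(\nu)+\lim_{l\to\infty}\frac1l\int\Phi(v|_l)\,d\nu\Big),
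$$
where $\nu$ runs over the invariant probability measures on $\Lambda$, $\ent$ denotes entropy, and $v|_l$ is the itinerary of length $l$. It suffices to show that this number is negative for small $\l$.

The orbit in \eqref{e.Wup} is exponentially close, away from its ends, to every orbit in $\Lambda$ with itinerary $v$. Also $\delta_v^{-1}\le C\|DT^{|v|}\|$ on such orbits. So for every $L$ the expression under the supremum is at most
$$
\mathcal P_L(\nu)=\ent(\nu)-(1+q)\int\zeta_L\,d\nu+qs\int\chi_L\,d\nu .
$$
If the claim fails, there are $\l_k\to0$ and invariant measures $\nu_k$ on $\Lambda_{\l_k}$ with $\mathcal P_L(\nu_k)\ge-1/k$ for all $L$. By (T1), a weak limit $\nu$ of a subsequence is supported on $\mathbb S=S_0\cap[-1,1]^3$. By Newhouse's theorem \cite{Ne}, entropy is upper semicontinuous in the measure for $C^\infty$ maps of compact manifolds. We apply it to a map that agrees with $T$ near $[-2,2]^3$, and get
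\begin{equation}\label{e.PL}
\mathcal P_L(\nu)\ge0\qquad\text{for all }L.
\end{equation}

\emph{Step 3: zero coupling.} The map $(\theta_1,\theta_0)\mapsto(\cos\theta_1,\cos\theta_0,\cos(\theta_1-\theta_0))$ presents $T|_{\mathbb S}$ as a factor of the toral automorphism given by $\theta_{l+1}=\theta_l+\theta_{l-1}$. It is a local diffeomorphism except over the four singular points of $\mathbb S$, where $\sin\theta_0=\sin\theta_1=0$. These points form an invariant set. Let $t$ be its $\nu$-measure. Then $\ent(\nu)\le(1-t)\log\phi$.

At almost every non-singular point, the Lyapunov exponents tangent to $\mathbb S$ are $\pm\log\phi$, by recurrence. The third exponent is zero, since $|\det DT|=1$. So $\chi_L\to\log\phi$ there.

We claim that also $\frac1L\log\Psi_L\to0$ at almost every non-singular point. Realize the character by upper triangular matrices
$$
\varrho(s_l)=\begin{pmatrix}e^{i\theta_l}&b_l\\0&e^{-i\theta_l}\end{pmatrix},
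$$
with $(b_1,b_0)=(0,1)$ if $\sin\theta_1\ne0$, and $(b_1,b_0)=(1,0)$ otherwise. The first rows of $I,\varrho(\sa),\varrho(\sa\sfb),\varrho(\sa\sfb\sa)$ are linearly independent over $\R$. So the numbers $|p_i^w|$ are bounded by a constant times $\|\varrho(w)\|$.

The corner entries satisfy $b_{l+1}=e^{i\theta_{l-1}}b_l+e^{-i\theta_l}b_{l-1}$. This recursion is a bounded $2\times2$ cocycle with determinant of modulus one. It has the nonzero solution $\sin\theta_l$, which is bounded and, by recurrence, does not tend to zero. By Oseledets' theorem, applied to an invariant lift of $\nu$ to the torus, both exponents vanish. So $b_l$ grows subexponentially.

A factor of length at most $\phi^L$ is a concatenation of $O(L)$ words $s_l$ with $l\le L+1$. The corner entry of the corresponding product is at most the sum of the moduli of the corner entries of its factors. This proves the claim.

Thus $\liminf\zeta_L\ge\log\phi$ at almost every non-singular point, while $\liminf\zeta_L\ge c_0$ and $\chi_L\le C_0$ everywhere on $\mathbb S$. By Fatou's lemma,
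$$
\limsup_{L\to\infty}\mathcal P_L(\nu)\le-t\big((1+q)c_0-qsC_0\big)-(1-t)q(1-s)\log\phi<0 .
$$
This contradicts \eqref{e.PL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.1}]
Let $\l_*=\l_{2/3}$ be given by Proposition \ref{p.weak}. For $\l<\l_*$ every phase is $\frac23$-regular, so by Proposition \ref{p.F} every $\mu_{\l,\omega}$ has property $(F_{2/3})$. By Proposition \ref{p.crit}, $\mu_{\l_1,\omega_1}*\mu_{\l_2,\omega_2}$ is absolutely continuous for all $\l_1,\l_2<\l_*$ and all $\omega_1,\omega_2$.
\end{proof}

\end{document}
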